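\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[top=1.3in,bottom=1.3in,left=1.2in,right=1.2in]{geometry}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\O{\mathcal O}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\HH{\mathbb H}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\U{\mathcal U}
\def\T{\mathcal T}
\def\y{\mathbf y}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{K\"ahler-Einstein metrics on moduli spaces of bundles\\ of rank two and three over arbitrary curves}
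\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, on every smooth projective curve of genus at least two, the moduli space of semistable bundles of rank two or three with any fixed determinant admits a K\"ahler-Einstein metric. It is K-stable unless it is $\P^3$. This gives components of Fano K-moduli spaces which compactify the moduli space of curves. The arguments are based on a sharp inequality for the canonical class of an optimal destabilizing center, valid on general Fano varieties, and on the birational geometry of Hecke transforms.
\end{abstract}

\section{Introduction}

A Fano variety admits a K\"ahler-Einstein (KE) metric exactly when it is K-polystable \cite{CDS,Tian,Li,LXZ}, and K-polystable Fano varieties form projective moduli spaces. To describe one of these spaces explicitly, one must first decide \emph{which members} of a given family are K-stable. This is known for few families of unbounded dimension. A model case is that of intersections of two quadrics, whose K-moduli spaces were determined by Spotti and Sun \cite{SS}. In dimension three such an intersection is a moduli space of bundles on a curve of genus two, and they observed that the K-moduli space is a classical compactification of the moduli space of these curves.

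In this article we consider curves of any genus. Let $C$ be a smooth complex projective curve of genus $g\geq 2$. Let $M=SU_C(r,\Lambda)$ be the moduli space of semistable bundles of rank $r$ with fixed determinant $\Lambda$ of degree $d$. It is a Fano variety of dimension $n=(r^2-1)(g-1)$, and it is smooth when $r$ and $d$ are coprime. It is expected to be K-stable for \emph{every} curve: this is Problem 9(1) in the list of Xu and Zhuang \cite{XZ} (see also the introduction of \cite{Zhao}). The case $r=g=2$ with $d$ odd is contained in \cite{AGP,SS}. For $r=2$, $d$ odd and a \emph{general} curve it is a theorem of Keller, as reported in \cite{XZ}. Stability of the tangent sheaf, which is a weaker property, was studied by Hwang \cite{Hw} and has been established in all ranks by Wang and Wen \cite{WW}.

Our main result solves the problem in ranks two and three, for the smooth and the singular moduli spaces alike.

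\begin{thm}\label{MT}
Let $C$ be any smooth projective curve of genus $g\geq2$, let $r\in\{2,3\}$, and let $\Lambda$ be any line bundle on $C$. Then $SU_C(r,\Lambda)$ is K-polystable, and hence admits a KE metric. It is K-stable, except when $r=g=2$ and $d$ is even, in which case it is $\P^3$.
\end{thm}

\begin{cor}\label{moduli}
Let $r\in\{2,3\}$ and let $d$ be prime to $r$. The assignment $C\mapsto SU_C(r,\Lambda)$ identifies the coarse moduli space of smooth curves of genus $g$ with an open subset of the K-moduli space of Fano $n$-folds.
\end{cor}

The proof does not estimate the volumes of individual valuations. Instead, we assume that $M$ is not K-polystable and study the subvariety $Z\subset M$ along which it is most unstable. We obtain two incompatible bounds for the canonical class of $Z$. The first has nothing to do with bundles. It says that the anticanonical degree of $Z$ is at least what it would be for a linear subspace of $\P^n$.

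\begin{thm}\label{slope}
Let $X$ be an $n$-dimensional $\Q$-Fano variety, with $H=-K_X$ and stability threshold $\delta$. Let $Z$ be the center of a divisor over $X$ which computes $\delta$. Assume that $Z$ is normal, has dimension $m\geq 1$, and meets the smooth locus of $X$. Then
$$-K_Z\cdot H^{m-1}\ \geq\ \Big(1-\delta\,\frac{n-m}{n+1}\Big)\,H^m\cdot Z .$$
\end{thm}

The second bound uses the group $G=\Pic(C)[r]\cong(\Z/r)^{2g}$, which acts on $M$ by tensor product. We call a projective variety \emph{acyclic} if a resolution of it has no non-zero holomorphic form of positive degree. The subvariety $Z$ can be chosen normal, acyclic and $G$-invariant.

\begin{thm}\label{inv}
Let $r\in\{2,3\}$ and put $L=-\frac12K_M$. Let $Z\subsetneq M$ be a normal, acyclic, $G$-invariant subvariety of dimension $m$. Then $Z$ meets the locus of stable bundles, and
$$m\geq\frac{2n}{r+1},\qquad -K_Z\cdot L^{m-1}\leq L^m\cdot Z.$$
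\end{thm}

For $r\leq 3$ and $\delta\leq1$ these two theorems contradict each other. In rank three the full strength of Theorem \ref{slope} is needed. The method does not reach $r\geq4$, which we leave open (see Section \ref{further}).

Several ideas are borrowed from earlier work. The use of bases adapted to two filtrations is due to Abban and Zhuang \cite{AZ}, and the treatment of destabilizing centers as log canonical centers to Zhuang \cite{Zhuang}. The divisibility argument of Section \ref{dimension} is of a classical kind; compare \cite{ELW,KZ}. Lemma \ref{parity} is modeled on the incompressibility of products of Severi-Brauer varieties \cite{KM}. The modifications in Section \ref{KE} follow Langton \cite{Lan}, and Hecke transforms go back to Narasimhan and Ramanan \cite{NR2}.

\section{Moduli of bundles and Hecke transforms}\label{prelim}

In this section we fix notation and collect some known facts. From now on $r\in\{2,3\}$, and $M_d$ denotes the moduli space for a determinant of degree $d$. Up to isomorphism it depends only on $\pm d$ modulo $r$. It has Picard number one and Gorenstein canonical singularities, and it is smooth at stable bundles \cite{DN}. We put $L=-\frac12K_{M_d}$. If $d$ is prime to $r$, then $M_d$ is a Fano manifold, so it is simply connected, and it carries a universal bundle.

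A \emph{family} over a smooth variety $S$ is a rank $r$ bundle $\E$ on $C\times S$ whose determinant has the form $\Lambda\boxtimes A$. We write $\E_y$ for its restriction to $\{y\}\times S$. For a rank $r$ bundle $P$ on $C$, put
\begin{equation}\label{lambda}
\lambda(\E)=-c_1\big(R\,\mathrm{pr}_{S*}(\E^*\otimes P)\big)-\frac{\chi}{r}\,c_1(A)\ \in\Pic(S),
\end{equation}
where $\chi\in r\Z$ is the Euler characteristic of $\E^*\otimes P$ on a fiber. This class does not depend on $P$.

\begin{lem}\label{theta}
Suppose that the general member of $\E$ is semistable, and let $f:S\dashrightarrow M_d$ be the classifying map. Then $\lambda(\E)-f^*L$ is $\Q$-effective. It is zero if all members are semistable.
\end{lem}

The second assertion is the computation of the canonical class in \cite{DN}. The first holds because a multiple of $L$ is generated by determinantal sections \cite{Fal}, and these pull back to regular sections for any family.

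Given a subbundle $\mathcal S\subset\E_y$, the \emph{modification of $\E$ along $\mathcal S$} is the family $\E^+\supset\E$ of sections having at most a simple pole at $y$, with polar part in $\mathcal S$. After trivializing $T_yC$ we have an exact sequence $0\to\E_y/\mathcal S\to\E^+_y\to\mathcal S\to0$. The kernel of the surjection $\E^*\to\mathcal S^*$ is $(\E^+)^*$, so (\ref{lambda}) gives
\begin{equation}\label{change}
\lambda(\E)=\lambda(\E^+)+c_1(\T),\qquad \T=\mathcal Hom(\E_y/\mathcal S,\mathcal S).
\end{equation}
Note that $\T$ is the tangent space, at $\E$, to the Grassmannian of subsheaves of $\E^+$ of this type.

Now let $P$ be a bundle of rank $r$, and let $\y=(y_1,\dots,y_N)$ be distinct points of $C$. We write $T(P,\y)\cong(\P^{r-1})^N$ for the variety of tuples of hyperplanes $H_i\subset P_{y_i}$. Such a tuple defines the \emph{Hecke transform}
$$E=\{s\in P : s(y_i)\in H_i\text{ for all }i\}.$$
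Conversely, $P$ is the modification of $E$ along lines $\ell_i\subset E_{y_i}$, with $\ell_i\cong P_{y_i}/H_i$ and $E_{y_i}/\ell_i=H_i$. The tangent space to the $i$-th factor of $T(P,\y)$ is
\begin{equation}\label{Ti}
T_i=\Hom(H_i,P_{y_i}/H_i)=\Hom(E_{y_i}/\ell_i,\ell_i).
\end{equation}
This is also the cotangent space of $\P(E_{y_i})$ at $\ell_i$. Throughout, $\P(\cdot)$ denotes the space of lines.

\begin{lem}\label{span}
Let $E$ be stable, let $N\geq n$, and let the $(y_i,\ell_i)$ be general. Then the Kodaira-Spencer map $\bigoplus T_i\to H^1(\End_0E)$ is onto. Moreover, as the $\ell_i$ vary, $P$ runs through a dense subset of its moduli space.
\end{lem}

\begin{proof}
The kernel of the transposed map consists of the $\theta\in H^0(\End_0E\otimes K_C)$ which preserve every $\ell_i$. A non-zero traceless $\theta$ does not preserve a general line at a general point, so each new pair $(y_i,\ell_i)$ cuts down this kernel until it is zero. The cokernel of the Kodaira-Spencer map of $P$, as the $\ell_i$ vary, is dual to the space of $\theta\in H^0(\End_0P\otimes K_C)$ preserving every $H_i$. This is the same space, so it also vanishes.
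\end{proof}

Finally, fix $y\in C$ and $d\in\{0,1\}$. The \emph{Hecke correspondence} $\HH$ parametrizes inclusions $E^-\subset E^+$ of semistable bundles with quotient $\C_y$, where $\det E^+=\Lambda$ has degree $d$. For $d=1$ it is the bundle of hyperplanes in $E^+_y$ over $M_1$. For $d=0$ it is the bundle of lines in $E^-_y$ over $M_{-1}$. In both cases $\HH$ is a smooth projective $G$-variety. It carries families $\E^-\subset\E^+$ of semistable bundles, which define equivariant morphisms
$$\pi_-:\HH\to M_{d-1},\qquad \pi_+:\HH\to M_d.$$
The fiber of $\pi_+$ over a stable bundle $E$ is the $\P^{r-1}$ of all hyperplanes in $E_y$.

\section{The canonical class of a destabilizing center}\label{centers}

In this section $X$ is any $\Q$-Fano variety of dimension $n$, and $H=-K_X$. For a prime divisor $E$ over $X$, let $A(E)$ be its log discrepancy and $S(E)$ its expected order of vanishing. A \emph{basis type divisor} is the $\Q$-divisor $D\sim_\Q H$ obtained by averaging and rescaling the divisors of a basis of $H^0(X,kH)$. By \cite{FO,BJ}, the stability threshold $\delta=\inf_E A(E)/S(E)$ is the limit, as $k\to\infty$, of the smallest log canonical threshold of such a divisor. We say that $E$ \emph{computes} $\delta$ if it attains the infimum.

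\begin{prop}\label{center}
Suppose that a finite group $G$ acts on $X$, and that $X$ is not K-polystable. Then $\delta\leq1$, and $\delta$ is computed by a $G$-invariant divisor whose center $Z$ is normal and acyclic.
\end{prop}

\begin{proof}
If $\delta<1$, then $X$ has a unique optimal destabilizing special test configuration \cite{BHLLX,LXZ}. It is induced by a divisor $E$ computing $\delta$, which is invariant by uniqueness. If $\delta=1$, there is a non-product $G$-equivariant test configuration with zero Futaki invariant \cite[Theorem 1.1]{Zhuang}. It is special by \cite{LX}, so it is induced by an invariant divisor $E$ with $A(E)=S(E)$ \cite{Fuj}.

In both cases, let $R=\bigoplus_kH^0(X,kaH)$ with $a$ sufficiently divisible. The graded ring of $R$ with respect to $\ord_E$ is the ring of a cone over the central fiber, which is a $\Q$-Fano variety. So it has rational singularities. Its part of weight zero is the homogeneous coordinate ring of $Z$, and this has rational singularities by Boutot's theorem \cite{Bou}. Hence $Z$ is normal with rational singularities, and $H^i(Z,\O_Z)=0$ for $i>0$. By Hodge symmetry on a resolution, $Z$ is acyclic.
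\end{proof}

We will use the following form of Kawamata's subadjunction \cite{Kaw} and of its inversion.

\begin{thm}[{\cite[Theorem 1.1]{FH}}]\label{adj}
Let $X'$ be a normal projective variety and $B'\geq0$ a $\Q$-divisor with $K_{X'}+B'$ $\Q$-Cartier. Let $Z'$ be a normal log canonical center of $(X',B')$; the pair is only assumed to be lc at the generic point of $Z'$. Then
$$(K_{X'}+B')|_{Z'}\equiv K_{Z'}+B_{Z'}+J,$$
where $B_{Z'}\geq 0$ and $J$ is the push-forward of a nef class from a birational model. A prime divisor of $Z'$ along which $(X',B')$ is not lc has coefficient greater than one in $B_{Z'}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{slope}]
Let $E$ be the divisor computing $\delta$. Choose $a>\delta$ such that $aH$ is very ample and $\mathcal I_Z(aH)$ is globally generated. Take general sections $s_0,\dots,s_m$ of $aH$, and put
$$H_0=\{s_0=0\},\qquad Y=\{s_1=\dots=s_m=0\}.$$
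Then $Y$ meets $Z$ transversally in finitely many points $x_j$. These are smooth points of $X$ and of $Z$, and they are not on $H_0$.

Fix a log resolution $\mu$ of $X$ on which $E$ appears. For each $j$, choose a component of $E\cap\mu^{-1}(Y)$ lying over $x_j$. At its generic point, $E$ and the $\mu^*s_i$ with $i\geq1$ form a normal crossing divisor. Fix a small rational $\epsilon>0$, and let $w_j$ be the monomial valuation there with weight $1$ on $E$ and weight $\epsilon$ on $s_1,\dots,s_m$. Then $A(w_j)=A(E)+m\epsilon$.

Any two filtrations of a vector space admit a common adapted basis \cite[Lemma 3.1]{AZ}. Let $D_k$ be the basis type divisor of a basis of $H^0(X,kaH)$ adapted to $\min_jw_j$ and to $\ord_{H_0}$. Put $b=\frac{m}{a(n+1)}$. We claim that, as $k\to\infty$,
\begin{align}
\ord_{H_0}(D_k)&=\tfrac1{a(n+1)}+o(1),\label{e1}\\
w_j(D_k)&\geq S(E)+b\epsilon+o(1),\label{e2}\\
\ord_E(D_k)&\geq S(E)-c_0\epsilon+o(1),\label{e3}
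\end{align}
where $c_0$ does not depend on $\epsilon$ or $k$.

The section ring $R$ of $aH$ is Cohen-Macaulay. For an ideal $I\subset R$ generated by a regular sequence of $p$ elements of degree one, the associated graded ring is a polynomial ring in $p$ variables over $R/I$. So the average $I$-adic order in degree $k$ is $\frac{p}{n+1}k+o(k)$. Taking $I=(s_0)$ gives (\ref{e1}).

Now take $I=(s_1,\dots,s_m)$ and a basis adapted to $I$ and to $\ord_E$. A section $s\in I^e$ satisfies $w_j(s)\geq\ord_E(s)+e\epsilon$ for all $j$. So the normalized average of $\min_jw_j$ over this basis is at least $S(E)+b\epsilon+o(1)$. This average is largest for a basis adapted to $\min_jw_j$, which gives (\ref{e2}).

Finally, write $\mu^*D_k=tE+D^*$ with $t=\ord_E(D_k)$. Then $w_j(D_k)\leq t+\epsilon\,\mathrm{mult}(D^*|_E)$, where the multiplicity is taken along the chosen component. It is bounded, because the class of $D^*|_E$ is bounded. So (\ref{e3}) follows from (\ref{e2}).

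Choose a rational $\delta'<\delta$. For large $k$ the pair $(X,\delta'D_k)$ is klt. Put $D_k'=D_k-\ord_{H_0}(D_k)H_0$, and let $\tau>0$ be the log canonical threshold of $\mathcal I_Z$ with respect to $(X,\delta'D'_k)$ at the generic point of $Z$. Since $A(E)=\delta S(E)$, (\ref{e3}) gives
\begin{equation}\label{tau}
\tau\leq(\delta-\delta')S(E)+\delta c_0\epsilon+o(1).
\end{equation}
Let $\Delta$ be the average of many general members of $|\mathcal I_Z(aH)|$, and put $B=\delta'D_k'+\tau\Delta$. Then $Z$ is a log canonical center of $(X,B)$, and by (\ref{e1})
\begin{equation}\label{classB}
B\equiv\Big(\delta'\frac n{n+1}+\tau a+o(1)\Big)H.
\end{equation}
Fix a rational number $0<\beta<\delta b$; note that $\delta b<1$. By (\ref{e2}), if $\delta'$ is close to $\delta$ and $k$ is large, then
\begin{equation}\label{nonlc}
A_{X,B}(w_j)<(m-\beta)\epsilon\quad\text{for all }j.
\end{equation}

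Let $\rho:X'\to X$ be the blow-up of $Y$, with exceptional divisor $F$ (if $m=1$, then $F=Y$). Put $B'=\rho^*B+(1-\beta)F\geq0$, so that
$$K_{X'}+B'=\rho^*(K_X+B)+(m-\beta)F.$$
The strict transform $Z'$ of $Z$ is the blow-up of $Z$ at the points $x_j$, and it is a log canonical center of $(X',B')$. The center of $w_j$ on $X'$ is the divisor $F_j=\rho^{-1}(x_j)$ of $Z'$, and $w_j(F)=\epsilon$. By (\ref{nonlc}), the pair $(X',B')$ is not lc along $F_j$. Theorem \ref{adj} therefore gives $B_{Z'}\geq F|_{Z'}$.

Let $\Gamma$ be a general fiber of the morphism $Z'\to\P^{m-1}$ defined by $s_1,\dots,s_m$. It avoids any given subset of codimension two, its image in $Z$ has class $(aH)^{m-1}$, and $F\cdot\Gamma=aH\cdot\Gamma$. Since $K_{Z'}=\rho^*K_Z+(m-1)F$ along $\Gamma$, intersecting the formula of Theorem \ref{adj} with $\Gamma$ gives
$$(K_X+B)\cdot\Gamma-K_Z\cdot\Gamma\geq\beta a\,H\cdot\Gamma.$$
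Now use (\ref{tau}) and (\ref{classB}). Let $k\to\infty$, $\delta'\to\delta$, $\beta\to\delta b$, and finally $\epsilon\to0$. We obtain
$$-K_Z\cdot\Gamma\geq\Big(1-\delta\frac n{n+1}+\delta\frac m{n+1}\Big)H\cdot\Gamma,$$
as claimed.
\end{proof}

\section{The dimension of an invariant subvariety}\label{dimension}

We return to the group $G=\Pic(C)[r]$. We will often use two elementary facts. The image of an acyclic variety under a rational map is acyclic. A variety which is fibered over an acyclic one, with rational general fiber, is acyclic.

\begin{lem}\label{lef}
Let $V$ be an acyclic projective $G$-variety on which every stabilizer has order at most $r$. Then $\dim V\geq(r-1)(2g-1)$.
\end{lem}

\begin{proof}
After an equivariant resolution we may assume that $V$ is smooth. Write $G=\langle\eta\rangle\times G'$ with $\eta$ non-trivial. Then $G'$ acts freely on the fixed locus $V^\eta$, and the eigenbundles of the conormal bundle descend to $V^\eta/G'$. Let $\omega$ be a primitive $r$-th root of unity. The holomorphic Lefschetz formula gives
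$$1=r^{2g-1}\,\chi\big(V^\eta/G',\ \Pi^{-1}\big),\qquad \Pi=\prod_i\big((1-\omega_i)-\omega_iu_i\big).$$
Here the $\omega_i\neq1$ are the eigenvalues of $\eta$ on the conormal bundle, and the $1+u_i$ are the corresponding K-theoretic Chern roots.

Each $1-\omega_i$ is a unit multiple of $1-\omega$ in $\Z[\omega]$. Expand $\Pi^{-1}$ on a component of dimension $e$. Terms of degree greater than $e$ in the $u_i$ do not contribute, and the others have denominators dividing $(1-\omega)^{(\dim V-e)+e}$. Hence $(1-\omega)^{\dim V}\in r^{2g-1}\Z[\omega]$. Since $r$ is a unit multiple of $(1-\omega)^{r-1}$, the result follows.
\end{proof}

A family $\E$ over a $G$-variety is called \emph{equivariant} if, for each $\eta\in G$, the pull-back $\eta^*\E$ is isomorphic to $\E\otimes\eta$ up to a line bundle from the base.

\begin{lem}\label{stable}
Let $V$ be an acyclic projective $G$-variety.
\begin{enumerate}
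\item There is no rational map $h:V\dashrightarrow\Pic(C)$ with $h(\eta v)=h(v)\otimes\eta^s$ for all $\eta\in G$, where $0<s<r$.
\item If $V$ is an invariant subvariety of $M_d$, then it meets the stable locus.
\item The general member of an equivariant family over an open subset of $V$ is stable.
\end{enumerate}
\end{lem}

\begin{proof}
Part 1 holds because a rational map from $V$ to an abelian variety is constant.

For part 2, suppose that the general point of $V$ is a non-stable polystable bundle. If it is the sum of a line bundle and a stable bundle of rank two, the line bundle contradicts part 1. Otherwise $V$ lies in the locus of sums of line bundles, which has dimension $(r-1)g$. The stabilizer of such a sum acts freely on the set of its summands, so it has order at most $r$. This contradicts Lemma \ref{lef}, since $g<2g-1$.

For part 3, if the general member is unstable, the determinant of its maximal destabilizing subbundle contradicts part 1. So it is semistable, and part 2 applies to the image of $V$ in the moduli space.
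\end{proof}

\begin{prop}\label{dim}
An acyclic $G$-invariant subvariety $Z\subset M_d$ has dimension at least $2(r-1)(g-1)=2n/(r+1)$.
\end{prop}

\begin{proof}
We may assume that $d\in\{0,1\}$. Since $Z$ meets the stable locus, $\pi_+^{-1}(Z)\subset\HH$ has a unique component dominating $Z$. It is acyclic and invariant, and has dimension $\dim Z+r-1$. By Lemma \ref{lef}, it suffices to show that stabilizers on $\HH$ have order at most $r$. (For $r=2$ the fixed loci on $\HH$ are described in \cite{AM}.)

A point of $\HH$ is a stable bundle $F$ together with a line or a hyperplane in $F_y$. Dualizing if necessary, assume that it is a line $\ell$. A non-trivial $\eta$ in the stabilizer gives an isomorphism $\phi_\eta:F\to F\otimes\eta$, unique up to a scalar. Since $H^0(C,\eta^j)=0$ for $0<j<r$, its characteristic polynomial has the form $t^r-c$. So $\phi_\eta$ has distinct eigenvalues on $F_y$. Normalize it to act trivially on $\ell$. This gives a representation of the stabilizer on $F_y$, in which no non-trivial element fixes a non-zero vector of $F_y/\ell$. Any character occurring in $F_y/\ell$ is therefore injective, and the stabilizer is cyclic.
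\end{proof}

\section{Hecke transforms of an invariant subvariety}\label{hecke}

In this section $Z\subsetneq M_d$ is an acyclic $G$-invariant subvariety, and $d$ is arbitrary. Let $N\geq n$. For a rank $r$ bundle $P$ of degree congruent to $d+N$ modulo $r$, let
$$Z_N(P,\y)\subset T(P,\y)$$
be the closure of the set of Hecke transforms $E\subset P$ which, after twisting by a line bundle, become stable bundles lying in $Z$. The twist is determined up to $G$, so its choice does not matter.

Let $\mathcal Z_N$ be the irreducible variety of tuples $(E,(y_i,\ell_i)_{i=1}^N)$, with $E\in Z$ stable and $\ell_i\in\P(E_{y_i})$. By Lemma \ref{span}, for general $(P,\y)$ the variety $Z_N(P,\y)$ is birational to a general fiber of the dominant map sending such a tuple to $(P,\y)$. In particular it is non-empty, and it has the same codimension in $T(P,\y)$ as $Z$ has in $M_d$. We write $\widetilde Z_N$ for a resolution of it. Our goal is the following.

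\begin{thm}\label{nonuni}
For very general $(P,\y)$, no component of $Z_N(P,\y)$ is uniruled.
\end{thm}

The proof compares two ways of computing $\chi(\widetilde Z_N,\O)$.

\subsection{Holomorphic forms}

In this subsection $d+N\equiv-1$ modulo $r$, and $P$ is a general point of $M_{-1}$.

\begin{lem}\label{parity}
The number $\chi(\widetilde Z_N,\O)$ is divisible by $r$.
\end{lem}

\begin{proof}
The varieties $T(P,\y)$ form a bundle over $S=M_{-1}\times C^N$, with tautological quotient line bundles $\mathcal Q_i$. A non-trivial $\eta\in G$ acts on this bundle and preserves the closure of the union of the general $Z_N(P,\y)$. Choose an equivariant resolution of that closure.

For $\mathbf a\in\{0,\dots,r-1\}^N$, let $\mathcal K_{\mathbf a}$ be the derived direct image on $S$ of $\bigotimes\mathcal Q_i^{-a_i}$ from this resolution. Its rank is $\chi_{\mathbf a}=\chi(\widetilde Z_N,\bigotimes\mathcal Q_i^{-a_i})$. Up to a line bundle from $M_{-1}$, we have $\eta^*\mathcal Q_i\cong\mathcal Q_i\otimes\mathrm{pr}_i^*\eta$. Hence, up to such a line bundle,
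$$\eta^*\det\mathcal K_{\mathbf a}\cong\det\mathcal K_{\mathbf a}\otimes\bigotimes_i\mathrm{pr}_i^*\eta^{-a_i\chi_{\mathbf a}}.$$
Since $H^1(M_{-1},\O)=0$, the restriction of $\det\mathcal K_{\mathbf a}$ to $\{P\}\times C^N$ does not depend on $P$. So $\eta^{a_i\chi_{\mathbf a}}$ is trivial for every $i$. Thus $r$ divides $\chi_{\mathbf a}$ whenever $\mathbf a\neq0$.

In the K-theory of $T(P,\y)$, the product $\prod_i(1-\mathcal Q_i^{-1})^{r-1}$ is the class of a point. We can choose this point outside $Z_N(P,\y)$, so the pull-back of the product to $\widetilde Z_N$ is zero. Expanding it expresses $\chi_0$ as an integral combination of the $\chi_{\mathbf a}$ with $\mathbf a\neq0$.
\end{proof}

\begin{lem}\label{barth}
For $N$ large, $\widetilde Z_N$ is connected. For each fixed $q>0$ and $N$ large, $H^0(\widetilde Z_N,\Omega^q)=0$.
\end{lem}

\begin{proof}
Put $h^q(N)=h^0(\widetilde Z_N,\Omega^q)$. We argue by induction on $q\geq0$. Let $\y$ consist of $N$ general points, let $\y'$ consist of $r$ further ones, and consider the projection
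$$Z_{N+r}(P,\y,\y')\to B=T(P,\y').$$
Every component dominates $B$, because $\mathcal Z_{N+r}$ is irreducible. The fiber over a general $b\in B$ is $Z_N(P_b,\y)$, where $P_b$ is the Hecke transform of $P$ at $b$. After a fixed twist, $P_b$ is a general point of $M_{-1}$.

For large $N$, the restriction of $q$-forms to a general fiber is injective. This is clear for $q=0$. For $q>0$, the fibers are connected and have no forms of degree $1,\dots,q-1$, by induction. So a $q$-form vanishing on the general fiber is pulled back from the rational variety $B$, and is zero. Hence $h^q(N+r)\leq h^q(N)$, and equality holds for $N$ large. For such $N$, every $q$-form on a general fiber extends to $\widetilde Z_{N+r}$.

Fix such an $N$, and fix $\y$. Let $\overline{\mathcal Z}\to M_{-1}$ be a smooth projective model of the family of the $Z_N(P,\y)$. The variety $\overline{\mathcal Z}$ is irreducible. It is acyclic, being fibered over $Z$ with general fiber $(\P^{r-1})^N$. Over an open set $V\subset M_{-1}$ we have the variation of Hodge structure on $H^q$ of the fibers, with its subbundle $F^q$ of holomorphic forms. By the previous paragraph, the pull-back of $F^q$ to $B$ under $b\mapsto P_b$ is spanned by single-valued flat sections.

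Restrict this to a general line in the last factor of $B$. Its image in $M_{-1}$ is the image under $\pi_-$ of a general line in a general fiber of $\pi_+:\HH\to M_0$, where $\HH$ is taken at a general point of $C$. Call these curves Hecke lines. By Lemma \ref{span}, their tangent directions at a general point span the tangent space of $M_{-1}$. So $F^q$ is a flat subbundle.

The morphism $\pi_-:\HH\to M_{-1}$ is smooth. Therefore a general Hecke line avoids any given subset of codimension two and is transverse to any given divisor. It does meet that divisor, since $M_{-1}$ has Picard number one. As $F^q$ has trivial monodromy along general Hecke lines, it has trivial monodromy around every divisor in $M_{-1}\setminus V$. As $M_{-1}$ is simply connected, $F^q$ is a constant local system. By Deligne's global invariant cycle theorem \cite{Del}, every holomorphic $q$-form on a general fiber is then the restriction of one on $\overline{\mathcal Z}$. This gives $h^0(N)=1$, and $h^q(N)=0$ for $q>0$.
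\end{proof}

\subsection{Rational curves}

Assume now, for a contradiction, that Theorem \ref{nonuni} fails for some $N$.

Take a very general $E\in Z$ and very general pairs $(y_i,\ell_i)$, for $i=1,2,\dots$. For a finite set $I$ of at least $n$ indices, these data give a very general point $x$ on a component $Z_I$ of one of the varieties $Z_{|I|}(P,\y)$. If $I\subset J$, then near $x$ the variety $Z_I$ is the slice of $Z_J$ obtained by fixing the hyperplanes with index in $J\setminus I$.

Let $R_I\subset\bigoplus_{i\in I}T_i$ be the tangent space at $x$ to the fiber of the maximal rationally connected (MRC) fibration of a resolution of $Z_I$. Recall that this fiber is smooth and projective, that it contains every rational curve through $x$, and that such a curve is free in it \cite[II.3 and IV.5]{Kol}. In particular $R_I\subset R_J$ for $I\subset J$.

Let $D_{I,i}\subset T_i$ be the projection of $R_I$. By symmetry, its dimension depends only on $|I|$. This dimension is non-decreasing in $|I|$, and by our assumption it is eventually positive. So it equals a constant $e\geq1$ for $|I|\geq N_0$.

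\begin{lem}\label{full}
We have $e=r-1$.
\end{lem}

\begin{proof}
We only need to exclude the case $r=3$, $e=1$. If $|I|,|I'|\geq N_0$ and $I\cap I'=\{i\}$, then
$$D_{I,i}=D_{I\cup I',i}=D_{I',i}.$$
So this line depends only on $(E,y_i,\ell_i)$, and it does so algebraically. By (\ref{Ti}), for general $(E,y)$ we obtain a line field in the cotangent bundle of the plane $\P(E_y)$. It is spanned by a form
$$\alpha_{E,y}\in H^0\big(\P(E_y),\Omega^1(k)\big)$$
with isolated zeros, unique up to a scalar. Necessarily $k\geq2$. We claim that $k=2$.

Take $|I|\geq N_0$ and a non-constant map from $\Gamma=\P^1$ to $Z_I$ through $x$. It corresponds to a family $\E$ of subsheaves $E_t\subset P$ over $\Gamma$. The forms $\alpha_{E_t,y}$ span a saturated line subsheaf $\mathcal N$ of the bundle on $C\times\Gamma$ with fibers $H^0(\P(E_{t,y}),\Omega^1(k))$.

Add a very general pair $(y_j,\ell_j)$, with $\ell_j\subset P_{y_j}=E_{t,y_j}$. Then $\Gamma$ becomes a curve in $Z_{I\cup\{j\}}$ whose $j$-th coordinate is constant. It is free in the MRC fiber, so the image of the tangent bundle of that fiber in $T_j|_\Gamma\cong\O^2$ is globally generated. This image has rank one, so it is a constant line. Hence, for general $y$, the form $\alpha_{E_t,y}$ on $\P(P_y)$ is independent of $t$ up to a scalar. It follows that $\mathcal N$ has degree zero on $\{y\}\times\Gamma$ for general $y$, and therefore for every $y$.

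Now choose $i\in I$ such that the $i$-th coordinate of $\Gamma$ has degree $p>0$. On $\Gamma$, the line bundle $\ell_i\cong P_{y_i}/H_i$ has degree $p$, and $H_i^*$ is globally generated of degree $p$. Evaluating $\alpha$ at $\ell_i$ gives a map
$$\mathcal N|_{\{y_i\}\times\Gamma}\otimes\ell_i^{\,k}\to T_i=H_i^*\otimes\ell_i,$$
which is non-zero at $x$. A line subsheaf of $H_i^*$ has degree at most $p$. So $kp\leq2p$, which proves the claim.

Thus $\alpha_{E,y}$ is a non-zero element of $H^0(\P(E_y),\Omega^1(2))=\wedge^2E_y^*$. Its kernel is a line in $E_y$. As $y$ varies, these lines define a line subbundle of $E$. The construction commutes with twisting by $G$, so this contradicts Lemma \ref{stable}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonuni}]
Fix $I$ with $|I|=N_0$. By Lemma \ref{full}, the space $R_{I\cup\{j\}}$ surjects onto $T_j$ for every $j\notin I$. So for all $J\supset I$,
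$$R_J+\bigoplus_{i\in I}T_i=\bigoplus_{j\in J}T_j.$$
The MRC quotient of $Z_J$ therefore has dimension at most $(r-1)N_0$. Holomorphic forms are pulled back from this quotient. Hence no $\widetilde Z_N$ with $N\geq N_0$ carries a non-zero form of degree greater than $(r-1)N_0$. By Lemma \ref{barth}, for large $N$ with $d+N\equiv-1$ modulo $r$ we get $\chi(\widetilde Z_N,\O)=1$. This contradicts Lemma \ref{parity}.
\end{proof}

\section{KE metrics on the moduli spaces}\label{KE}

It remains to turn Theorem \ref{nonuni} into a bound for $K_Z$. Let $d\in\{0,1\}$, and let $Z\subsetneq M_d$ be as in Theorem \ref{inv}. Let $Y$ be an equivariant resolution of the component of $\pi_+^{-1}(Z)$ which dominates $Z$. Then $Y$ is acyclic, and the general fiber of $Y\to Z$ is $\P^{r-1}$. We choose the resolution to be an isomorphism over a dense open subset of $Z$. We work on $Y$ because it carries a universal bundle even when $d=0$.

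\begin{prop}\label{psef}
The class $K_Y+\pi_-^*L$ is pseudo-effective.
\end{prop}

We use slopes of sheaves with respect to a movable curve class. Harder-Narasimhan filtrations exist in this setting, and $\mu_{\max}$ is additive under tensor products \cite{GKP}. We also use the following consequence of \cite{BDPP} and \cite[Theorem 1.1]{CP}. If the very general leaf of an algebraically integrable foliation $\F$ on a projective manifold is not uniruled, then $K_\F=-c_1(\F)$ is pseudo-effective.

\subsection{Proof of Proposition \ref{psef}}

Let $\E^0\subset\E^1$ be the pull-backs to $Y$ of $\E^-\subset\E^+$. These are equivariant families. We write $\lambda_j=\lambda(\E^j)$, so that $\lambda_0=\pi_-^*L$ and $\lambda_1=\pi_+^*L$.

Suppose that the proposition is false. By \cite{BDPP} there is an integral movable class $\gamma_0$ with $(K_Y+\lambda_0)\cdot\gamma_0<0$. We average it over $G$, multiply it by a large integer, and add an invariant complete intersection class. In this way we may assume that $\gamma_0$ is $G$-invariant and positive on every non-zero effective divisor.

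Let $l$ be the class of a line in a general fiber of $Y\to Z$. Let $\T_1$ be the bundle in (\ref{change}) for the modification $\E^0\subset\E^1$. It restricts to the tangent bundle on a general fiber. Hence $\lambda_1\cdot l=0$ and $(K_Y+\lambda_0)\cdot l=0$, and every quotient of $\T_1$ of positive rank has positive degree on $l$. Put $\gamma=\gamma_0+tl$. For a large integer $t$ we then have
\begin{equation}\label{gamma}
(K_Y+\lambda_0)\cdot\gamma<0,\qquad \mu_{\min}(\T_1)>0,\qquad \lambda_1\cdot\gamma<t.
\end{equation}
Here and below, slopes are taken with respect to $\gamma$. All sheaves will be defined on an invariant open set $Y^\circ\subset Y$ whose complement has codimension at least two, and we shrink $Y^\circ$ as needed.

\subsubsection*{Step 1: semistable reduction along the curve}

Suppose that $\E^j$ has been constructed for some $j\geq1$, and that $\E^j_y$ is unstable for some $y\in C$. Let $\E^{j+1}$ be the modification of $\E^j$ along the maximal destabilizing subsheaf of $\E^j_y$, and let $\T_{j+1}$ be the corresponding bundle in (\ref{change}). Then
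$$\mu_{\min}(\T_{j+1})>0,\qquad \lambda_j=\lambda_{j+1}+c_1(\T_{j+1}).$$
The family $\E^{j+1}$ is equivariant, because $\gamma$ is invariant. So its general member is stable by Lemma \ref{stable}, and $\lambda_{j+1}$ is $\Q$-effective by Lemma \ref{theta}.

The non-negative integers $\lambda_j\cdot\gamma$ strictly decrease, so the process stops. We reach a family $\E'=\E^s$ such that $\E'_y$ is semistable \emph{for every} $y\in C$. Write $\det\E'=\Lambda'\boxtimes A$ and $\lambda'=\lambda_s$. The common slope of the $\E'_y$ is $\nu=A\cdot\gamma/r$.

By (\ref{gamma}) we have $\lambda'\cdot\gamma_0+t\,\lambda'\cdot l<t$, and both terms are non-negative. So $\lambda'\cdot l=0$. By Lemma \ref{theta}, the classifying map of $\E'$ contracts the general fiber of $Y\to Z$. The closure $Z'$ of its image therefore has dimension at most $\dim Z<n$. It is acyclic and invariant, so Theorem \ref{nonuni} applies to $Z'$.

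\subsubsection*{Step 2: the slope of a Picard bundle}

Let $P_0$ be a very general bundle of rank $r$ on $C$. Let $\xi$ be a line bundle with a base point free pencil of sections $W\subset H^0(C,\xi)$. For large $k$, put
$$\U_k=\mathrm{pr}_{Y*}(\E'^*\otimes P_0\otimes\xi^k).$$
This is a vector bundle on $Y^\circ$.

\begin{lem}\label{pencil}
The numbers $\mu_k=\mu_{\max}(\U_k^*)-\nu$ tend to zero.
\end{lem}

\begin{proof}
Evaluation at finitely many points of $C$ embeds $\U_k$ in a sum of bundles $\E'^*_y$. So all the Harder-Narasimhan slopes of $\U_k^*$ are at least $\nu$. By (\ref{lambda}), $\deg\U_k^*-\nu\rk\U_k=\lambda'\cdot\gamma$. Hence the maximal destabilizing subsheaf $\mathcal S_k\subset\U_k^*$ satisfies
\begin{equation}\label{rankS}
0\leq\mu_k\rk\mathcal S_k\leq\lambda'\cdot\gamma.
\end{equation}
Each non-zero $w\in W$ gives a surjection $w:\U_{k+1}^*\to\U_k^*$. Its kernel is an iterated extension of bundles $\E'_y$, so it is semistable of slope $\nu$. If $\mu_{k+1}>0$, then $w$ is non-zero on $\mathcal S_{k+1}$. It follows that the sequence $\mu_k$ is non-increasing.

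Suppose that its limit is positive. By (\ref{rankS}) the ranks of the $\mathcal S_k$ are bounded, so $\mu_k$ is eventually constant. Then $w$ maps $\mathcal S_{k+1}$ into $\mathcal S_k$. The kernel of this map, if non-zero, would have slope $\nu+\mu_k>\nu$, which is impossible. So the map is injective, and the ranks are eventually constant as well.

For such $k$, the determinant of $w:\mathcal S_{k+1}\to\mathcal S_k$ is a non-zero section of a fixed line bundle of degree zero. This line bundle must be trivial, because $\gamma$ is positive on non-zero effective divisors. Thus $w\mapsto\det w$ is a homogeneous polynomial of positive degree on $W\cong\C^2$ which vanishes only at the origin. This is absurd.
\end{proof}

\subsubsection*{Step 3: the determinant fibration}

Fix a large $k$, and write $P=P_0\otimes\xi^k$, $\U=\U_k$ and $N=\deg P-\deg\Lambda'$. Then $\rk\U=rN-r^2(g-1)$. The projective bundle $X=\P(\U)\to Y^\circ$ parametrizes a point $z\in Y^\circ$ together with a non-zero map $\phi:E'_z\to P$, up to scalars.

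Let $X^\circ$ be the open set where $\det\phi$ is not identically zero. Its complement has codimension at least two, since for large $k$ the values of $\phi$ at two points of $C$ can be prescribed arbitrarily. We have morphisms
$$X^\circ\xrightarrow{\ \psi\ }\Quot\longrightarrow|\det P\otimes\Lambda'^{-1}|\cong\P^{N-g},$$
where $\Quot$ is the variety of subsheaves of colength $N$ in $P$ with determinant $\Lambda'$. Let $\G\subset\F\subset T_{X^\circ}$ be the kernels of the differentials of $\psi$ and of the composite map.

Over a general divisor $\sum y_i$, the closure of the image of $\psi$ has fiber $Z'_N(P,\y)$. In particular the composite map is dominant. Since $P_0$ is very general, so is the pair $(P,\y)$, for a very general divisor in the linear system. By Theorem \ref{nonuni}, no component of this fiber is uniruled.

Put $\zeta=c_1(\O_X(1))-A/r$. The hyperplane class of $\P^{N-g}$ pulls back to $r\zeta$, and (\ref{lambda}) gives $K_X=K_Y+\lambda'-(\rk\U)\zeta$. The sheaf $T_{X^\circ}/\F$ is a subsheaf of full rank of the pull-back of $T_{\P^{N-g}}$. Hence
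\begin{equation}\label{KF}
-c_1(\F)\leq K_X+(N-g+1)r\zeta=K_Y+\lambda'+b\zeta,\qquad b=r(r-1)(g-1),
\end{equation}
where $\leq$ means that the difference is effective. The essential point is that $b$ does not depend on $k$.

Let $Q\to\P^{N-g}$ be a smooth projective model of the image of $\psi$. By flattening, we can choose it so that no divisor of $X^\circ$ is mapped into a subset of codimension two of $Q$. Let $\F_Q$ be the foliation by its fibers. Then $K_{\F_Q}$ is pseudo-effective. The map $\F/\G\to\psi^*\F_Q$ is regular in codimension one and is generically an isomorphism. Together with (\ref{KF}), this shows that
\begin{equation}\label{class}
K_Y+\lambda'+b\zeta+c_1(\G)\geq\psi^*K_{\F_Q}.
\end{equation}

Next we bound $\G$. The map $\psi$ lifts to a morphism from $X^\circ$ to the variety of chains
$$E^0\subset E^1\subset\dots\subset E^s\subset P,$$
which is a tower of Grassmann bundles over $\Quot$. This lift is generically injective. Indeed, the pair $E^0\subset E^1$ determines the general point $z\in Y$, and the subsheaf $E^s\subset P$ then determines $\phi$ because $E'_z$ is stable. So $\G$ embeds in the relative tangent bundle of the tower, which has a filtration with quotients pulled back from $\T_1,\dots,\T_s$. Therefore $\det\G$ maps non-trivially to the pull-back of some bundle $\mathcal W=\bigotimes_j\wedge^{e_j}\T_j$. All Harder-Narasimhan slopes of the $\T_j$ are positive, so
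\begin{equation}\label{W}
\mu_{\max}(\mathcal W)\leq\sum_j\deg\T_j=(\lambda_0-\lambda')\cdot\gamma.
\end{equation}

The left side of (\ref{class}) is, in codimension one, the restriction of a pseudo-effective class on a smooth compactification of $X^\circ$. An ample class on that compactification restricts to $b'\zeta+A'$, with $A'$ a class on $Y$. Add $\epsilon$ times this ample class, for a small rational $\epsilon>0$. A sufficiently divisible multiple $h$ of the sum then has a section. Pushing it forward to $Y^\circ$, we obtain a non-zero section of
$$\Sym^h\mathcal W\otimes\Sym^{h(b+\epsilon b')}\U^*\otimes\O\Big(h\big(K_Y+\lambda'+\epsilon A'-(b+\epsilon b')A/r\big)\Big).$$
This bundle must have $\mu_{\max}\geq0$. Dividing by $h$, using (\ref{W}) and letting $\epsilon\to0$, we get
$$(K_Y+\lambda_0)\cdot\gamma+b\mu_k\geq0.$$
For large $k$, this contradicts (\ref{gamma}) and Lemma \ref{pencil}. Proposition \ref{psef} is proved.\qed

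\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{inv}]
We may assume that $d\in\{0,1\}$. The first two assertions are Lemma \ref{stable}(2) and Proposition \ref{dim}.

For the last one, let $\Gamma\subset Z$ be a very general complete intersection curve of divisors in a large multiple of $L$. It lies in the smooth locus of $Z$, and its preimage $Y_\Gamma\subset Y$ is smooth. By Proposition \ref{psef} and adjunction, the class
$$K_{Y_\Gamma/\Gamma}+K_Z|_\Gamma+\pi_-^*L$$
is pseudo-effective on $Y_\Gamma$. The same holds on every smooth blow-up of $Y_\Gamma$.

By Tsen's theorem, $Y_\Gamma\to\Gamma$ has a section. Pulling back $\E^+$ along it gives a family $\E$ of semistable bundles over $\Gamma$, with $\lambda(\E)=L|_\Gamma$. The bundle $\Sigma\to\Gamma$ of hyperplanes in $\E_y$ is birational to $Y_\Gamma$. By (\ref{change}), the family of Hecke transforms over $\Sigma$ has $\lambda=L|_\Gamma-K_{\Sigma/\Gamma}$. By Lemma \ref{theta}, this class exceeds the pull-back of $L$ under the rational map $\pi_-$ by a $\Q$-effective class.

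Pushing the pseudo-effective class above forward to $\Sigma$, we find that
$$K_{\Sigma/\Gamma}+K_Z|_\Gamma+\big(L|_\Gamma-K_{\Sigma/\Gamma}\big)$$
is pseudo-effective. This is the pull-back of $(K_Z+L)|_\Gamma$, so $(K_Z+L)\cdot\Gamma\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
Suppose that $M$ is not K-polystable. Let $Z$ be the center given by Proposition \ref{center} for the action of $G=\Pic(C)[r]$, and put $m=\dim Z$. By Theorem \ref{inv}, the subvariety $Z$ meets the smooth locus of $M$, and $m\geq2n/(r+1)\geq n/2$. Since $\delta\leq1$ and $-K_M=2L$, Theorem \ref{slope} gives
$$-K_Z\cdot L^{m-1}\geq\frac{2(m+1)}{n+1}\,L^m\cdot Z>L^m\cdot Z.$$
This contradicts Theorem \ref{inv}. So $M$ is K-polystable, and it admits a KE metric by \cite{CDS,Tian,Li,LXZ}.

A K-polystable Fano variety with finite automorphism group is K-stable. The group $\mathrm{Aut}(M)$ is finite when $d$ is prime to $r$ by \cite{NR}, and when $g\geq3$ by \cite{KP}. Apart from $\P^3$, this leaves the case $r=3$, $g=2$, $d=0$. There $M$ is a double cover of $\P^8$, branched along the dual of the Coble cubic \cite{Ort}, and this cubic is singular along a non-degenerate abelian surface. The connected linear group $\mathrm{Aut}^0(M)$ preserves that surface, so it fixes it pointwise. Hence it is trivial.
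\end{proof}

\begin{proof}[Proof of Corollary \ref{moduli}]
By Theorem \ref{MT}, the assignment defines a morphism to the K-moduli space. By \cite{NR}, the manifold $M$ determines $C$, and the local deformations of $M$ are exactly those induced by deformations of $C$. So the morphism is injective and has open image. Along this image the K-moduli space is locally a finite quotient of a manifold, hence normal. The claim follows from Zariski's main theorem.
\end{proof}

\begin{rmk}
For hyperelliptic $C$, the space $SU_C(2,\Lambda)$ of odd degree is the variety of $(g-2)$-planes in a smooth intersection of two quadrics in $\P^{2g+1}$ \cite{DR}. So all these varieties are KE.
\end{rmk}

\section{Further KE moduli examples: questions}\label{further}

Theorem \ref{slope} and Proposition \ref{center} apply to any Fano variety, and in particular to moduli of bundles of any rank. The main obstacle for larger $r$ is the dimension bound. For a prime $r$, the fixed point argument of Section \ref{dimension} can only give $m\geq2n/(r+1)$, and this is less than $n/2$ once $r>3$. A different idea seems to be needed to exclude small destabilizing centers.

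Corollary \ref{moduli} produces projective compactifications of the moduli space of curves by K-polystable Fano varieties. For $r=g=2$, the compactification is the moduli space of pseudostable curves \cite{SS}. In general its boundary is unknown; this is Problem 9(2) of \cite{XZ}.

\begin{prob}
For $r=2$ and $d$ odd, is this compactification the moduli space of pseudostable curves in every genus?
\end{prob}

\end{document}
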